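# Global bounded classical solutions of triangular cross-diffusion systems in every dimension and for all exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the triangular reaction–cross-diffusion system of Desvillettes and Trescases has global, uniformly bounded classical solutions in every space dimension, with no restriction on the four reaction exponents. This includes the triangular Shigesada–Kawasaki–Teramoto (SKT) system without self-diffusion, for which large-data regularity was known only up to dimension four. The result persists when power-law self-diffusion is added to either equation. It follows from an $L^1$–$L^\infty$ smoothing estimate that requires no logistic damping.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge1$, be a smooth bounded connected domain with outer normal $\nu$. All systems below carry the boundary conditions $\partial_\nu u=\partial_\nu v=0$ and initial data $u_{in},v_{in}\ge0$. Desvillettes and Trescases [DT] studied

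$$
\begin{aligned}
u_t&=\Delta[(d_u+\phi(v))u]+u(r_u-r_au^a-r_bv^b),\\
v_t&=d_v\Delta v+v(r_v-r_cv^c-r_du^d),
\end{aligned}\tag{1}
$$

where all constants and exponents are positive and $0\le\phi\in C^1([0,\infty))$. The triangular SKT system [SKT] without self-diffusion is the case $a=b=c=d=1$, $\phi(v)=d_{12}v$. The power-law version with possible self-diffusion is

$$
\begin{aligned}
u_t&=\Delta[(d_u+d_{11}u^\alpha+d_{12}v^{\alpha_1})u]+u(r_u-r_au^a-r_bv^b),\\
v_t&=\Delta[(d_v+d_{22}v^{\alpha_2})v]+v(r_v-r_cv^c-r_du^d),
\end{aligned}\tag{2}
$$

with $d_{ij}\ge0$ and $\alpha,\alpha_1,\alpha_2>0$.

### 1.1 Previous results

To my knowledge, the best results for large data are the following.

* **System (1).** Global classical solutions exist if $d<a$ (Yamada [Ya]; [DT, Theorem 1]). In that range, [DT] also gives weak solutions for $u_{in}\in L^p$, $p>1$. For $a\le d$, [DT, Theorem 2] gives weak solutions if $a\le1$, $d\le2$ and $u_{in}\in L^2$.
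* **SKT without self-diffusion.** Global regular solutions exist for $N=2$ (Lou–Ni–Wu [LNW]), for small cross-diffusion (Choi–Lui–Yamada [CLY]), and for $N\le4$ (Bouton–Desvillettes–Dietert [BDD]). Bertolino [Be] gives a recent account and refined blow-up criteria.
* **SKT with $d_{11}>0$.** Global smooth solutions exist in every dimension (Hoang–Nguyen–Phan [HNP]). They are uniformly bounded on convex domains with $N\le9$ (Tao–Winkler [TW]).
* **System (2).** Trescases [Tr] obtained weak solutions, for $d_{11}>0$ under the conditions $d<2+\alpha$ and $a<1+\alpha$. Guerand–Menegaki–Trescases [GMT] obtained smooth solutions for $d_{11}>0$, with the powers regularized at zero, provided that
$$d<\tfrac12\max\{1+a,\,2+\alpha,\,a+\alpha,\,2\alpha+\tfrac2N\},\qquad d<\max\Big\{\tfrac{8\alpha(N+1)}{(N^2-4)_+},\tfrac{4\alpha+2a}{N+2}\Big\}.$$

### 1.2 New results

**Theorem 1.** *Let $N\ge1$ and $a,b,c,d>0$ be arbitrary. Let $0\le v_{in}\in L^\infty(\Omega)$ and $0\le u_{in}\in L^p(\Omega)$, where $1<p\le\infty$. If $p<\infty$, assume $d<p+\max\{a,2p/N\}$. Then (1) has a global weak solution with the following properties.*

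1. *For every $\tau>0$ there is $C_\tau$, independent of the initial data, such that*
$$\|u(t)\|_\infty+\|v(t)\|_\infty\le C_\tau\qquad(t\ge\tau).\tag{3}$$
*If $p=\infty$, the solution is bounded on $(0,\infty)\times\Omega$.*
2. *If $\phi\in C^{2+\beta}_{loc}([0,\infty))$ for some $\beta\in(0,1)$, the solution is classical for $t>0$.*
3. *If moreover $u_{in},v_{in}\in C^{2+\beta}(\overline\Omega)$ satisfy the Neumann condition, the solution is classical on $[0,\infty)\times\overline\Omega$. It is then the unique classical solution if $b,d\ge1$.*

Weak solutions are understood as in [DT]. That is, $u,v\ge0$, and locally on $[0,\infty)\times\overline\Omega$ we have $u\in L^{\max(1+a,d)}$, $v\in L^\infty$ and $\nabla u,\nabla v,\nabla(\phi(v)u)\in L^1$. The equations and initial conditions hold in divergence form against test functions in $C^1_c([0,\infty)\times\overline\Omega)$. The hypotheses of Theorem 1 are weaker than those of both main theorems of [DT].

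We deduce Theorem 1 from a result for the more general system

$$u_t=\Delta[\mu(v)u+\Sigma(u)]+uf(u,v),\qquad v_t=\nabla\cdot(D(v)\nabla v)+vg(u,v).\tag{4}$$

We make the following assumptions.

* **(H1)** The functions $\mu,D:[0,\infty)\to(0,\infty)$ are locally Hölder continuous, and $f,g$ are continuous on $[0,\infty)^2$. The function $\Sigma\in C^1([0,\infty))$ is nondecreasing. All five functions are $C^\infty$ for positive arguments.
* **(H2)** There is $V_0$ such that $g\le0$ for $v\ge V_0$. For every $V$ there are $K,q>0$ such that
$$f(u,v)\le K,\qquad -K(1+u)^q\le vg(u,v)\le K\qquad(u\ge0,\ 0\le v\le V).$$
* **(H3)** Either $\Sigma\equiv0$, or there are $\alpha,C>0$ such that $\Sigma'(u)\ge u^\alpha/C$ and $|\Sigma''(u)|\le Cu^{\alpha-1}$ for $u\ge1$.

**Theorem 2.** *Assume (H1)–(H3). Let $u_{in},v_{in}\in W^{1,r}(\Omega)$, $r>\max\{N,2\}$, be positive on $\overline\Omega$. If the five functions are smooth up to zero, nonnegative data are allowed. Then (4) has a unique global solution in $C([0,\infty);W^{1,r})\cap C^\infty((0,\infty)\times\overline\Omega)$.*

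*Let $V\ge\max\{V_0,\|v_{in}\|_\infty\}$ and $L=\sup_{0\le t\le T}\|u(t)\|_1$. Then $v\le V$, and for $0<t\le T$ and every $\varepsilon>0$,*

$$\|u(t)\|_\infty\le C_\varepsilon\big[(1+L)(1+t^{-N/2})\big]^{1+\varepsilon}\qquad\text{if }\Sigma\equiv0,\tag{5}$$

$$\|u(t)\|_\infty\le C\,(1+L+t^{-1/\alpha})\qquad\text{if }\Sigma\not\equiv0.\tag{6}$$

*The constants are independent of $T$ and depend on the data only through $V$.*

**Corollary 3.** *In every dimension, for all $d_{ij}\ge0$ and all positive exponents, system (2) has a unique global classical solution for data as in Theorem 2. This solution is bounded and satisfies (3).*

Theorem 2 also covers the regularized system of [GMT] for all exponents. It further gives uniformly bounded solutions of the undamped system $u_t=\Delta(\mu(v)u)$, $v_t=\Delta v-u^dv$.

### 1.3 Method

Let $M=\sup u$. The function $v$ is regular below a length scale $M^{-C}$, so only $O(\log M)$ scales matter.

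Since $v$ is a bounded subsolution, at each point $\mu(v)$ is nearly constant in the mean on all but a bounded number of scales. This number does not depend on $M$. On each remaining scale, shrinking the scale by a factor $\theta$ increases a suitable average of $u$ by at most a factor $C_0$ that is *independent of $\theta$*. For small $\theta$ this gives $M\le CM^\varepsilon$.

With self-diffusion, the cross-diffusion is a small perturbation at height $M$ in a Hölder norm of small exponent, and we construct a barrier.

Several ingredients have known origins. Counting bad scales with a monotone quantity is the principle of quantitative differentiation, as in [CN]. Shi–Wang–Yang [SWY] use a related qualitative fact for the chemotaxis–consumption system: rescalings of the signal converge to a constant. Lemma 5 below combines the duality method of Pierre–Schmitt [PS] with the resolvent comparison of Fujie–Jiang [FJ].

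## 2. Standard tools

In (T2)–(T4), $A=A(t,x)$ is a scalar coefficient with $0<\lambda\le A\le\Lambda$.

**(T1) Heat kernel** [GS, Lu]. Let $P_t$ be the Neumann heat semigroup and $G_t(x,y)$ its kernel, which is symmetric and has mass one. For $t>0$,

$$G_t\ge C^{-1}t^{-N/2}e^{-C|x-y|^2/t},\qquad G_t+t|\partial_tG_t|\le C\min\{t,1\}^{-N/2}e^{-|x-y|^2/(Ct)}.$$

For $t\le1$, $\|\nabla P_tF\|_\infty\le Ct^{-1/2}\|F\|_\infty$.

**(T2) Hölder estimate** [LSU, Li]. There are $\gamma_0\in(0,1)$ and $C$, depending only on $\Omega,\lambda,\Lambda$, with the following property. Suppose $w_t=\nabla\cdot(A\nabla w+B)+F$ on $[t_0-s,t_0]\times\Omega$, with $s\le1$ and zero flux at the boundary. Then on $[t_0-s/2,t_0]\times\overline\Omega$,

$$|w(t,x)-w(t',x')|\le C\Big(\frac{|t-t'|+|x-x'|^2}{s}\Big)^{\gamma_0/2}(\|w\|_\infty+\|B\|_\infty+\|F\|_\infty).$$

**(T3) Weak Harnack inequality** [Mo, Li]. For $x_0\in\overline\Omega$ put
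$$Q(s)=[-s,0]\times\{y\in\overline\Omega:|y-x_0|\le\sqrt s\}.$$
There is $s_\Omega\in(0,1]$ such that the following holds for $s\le s_\Omega$ and $0<\eta\le1/16$. If $w\ge0$ and $w_t\ge\nabla\cdot(A\nabla w)$ in $Q(s)$, with $\partial_\nu w=0$ on $\partial\Omega$, then

$$s^{-1-N/2}\iint_{Q(s/4)\cap\{t\le-2\eta s\}}w\le C(\eta,\Omega,\lambda,\Lambda)\inf_{Q(\eta s)}w.$$

This form follows from the interior inequality by flattening the boundary, reflecting evenly, and using a finite chain of cylinders.

**(T4) Linear regularity** [LSU, Li]. Let $A$ be uniformly continuous and $1<r<\infty$. A bounded solution of $w_t=A\Delta w+F$, $\partial_\nu w=0$, with $F\in L^r$, satisfies $W^{2,1}_r$ estimates away from the initial time. These hold up to the initial time for $C^2$ data satisfying the Neumann condition. For $r>N+2$ they give Hölder bounds for $w$ and $\nabla w$. If $A$ and $F$ are Hölder continuous, the corresponding Schauder estimates hold.

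**(T5) Local existence** [Am]. Under the hypotheses of Theorem 2, there is a unique maximal solution of the stated regularity on an interval $[0,T^*)$. It is positive, or nonnegative in the case of coefficients smooth up to zero. If $T^*<\infty$, then its $W^{1,r}$ norm is unbounded or, in the positive case only, the infimum of one component is zero.

**Conventions for Sections 3 and 4.** We consider this local solution on $[0,T]$, with $T<T^*$. The maximum principle gives $0\le v\le V$. Fix $\lambda,\Lambda$ with $\lambda\le\mu,D\le\Lambda$ on $[0,V]$.

Constants may depend on $\Omega,V,K,q,\lambda,\Lambda,\Sigma$ and on the Hölder exponent and norm of $\mu$ on $[0,V]$. Any further dependence is indicated.

Suppose $M\ge1$ and $u\le M$ on $[t_0-s,t_0]\subset(0,T]$, with $s\le1$. Apply (T2) to $v$, and note that $\mu$ is Hölder continuous with every sufficiently small exponent. With $q_1=q/\gamma_0$, we find $\gamma_1\in(0,1)$ such that for all $0<\gamma\le\gamma_1$,

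$$|\mu(v(t,x))-\mu(v(t',x'))|\le CM^{q_1\gamma}\Big(\frac{|t-t'|+|x-x'|^2}{s}\Big)^{\gamma/2}\tag{7}$$

on $[t_0-s/2,t_0]\times\overline\Omega$.

## 3. The estimate without self-diffusion

In this section $\Sigma\equiv0$ and $A=\mu(v)$. Fix $x_0\in\overline\Omega$, $t_0\le T$ and $0<s_0\le1$ with $s_0<t_0$. In the proofs we translate time so that $t_0=0$. For $s\le s_0$ define

$$\omega(s)=\min_{\bar A\in[\lambda,\Lambda]}\ s^{-1-N/2}\int_{-s}^0\!\int_\Omega|A(t,y)-\bar A|\,e^{-|y-x_0|/\sqrt s}\,dy\,dt.$$

### 3.1 There are boundedly many bad scales

**Lemma 4.** *For $\theta\in(0,1/2]$ and $\delta>0$ there is $n(\theta,\delta)$, independent of $x_0,t_0,s_0$ and of the solution, such that $\omega(\theta^ks_0)>\delta$ for at most $n(\theta,\delta)$ integers $k\ge0$.*

*Proof.* On $[-s_0,0]$ the function $\tilde v=v-Kt$ satisfies
$$\tilde v_t\le\nabla\cdot(D(v)\nabla\tilde v),\qquad v\le\tilde v\le V+K.$$
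The function $S(s)=\sup_{Q(s)}\tilde v$ is nondecreasing, with values in $[0,V+K]$.

Let $0<\kappa\le1/4$ and $s\le\kappa s_\Omega s_0$. Apply (T3) on $Q(s/\kappa)$, with $\eta=\kappa^2$, to $w=S(s/\kappa)-\tilde v$. On the set
$$E=[-s,-2\kappa s]\times\{y\in\Omega:|y-x_0|^2\le s/(4\kappa)\}$$
this gives
$$s^{-1-N/2}\iint_Ew\le C_\kappa\,[S(s/\kappa)-S(\kappa s)].$$

Put $\bar v=\min\{S(s/\kappa),V\}$ and $\bar A=\mu(\bar v)$. On $E$ we have $0\le\bar v-v\le w+Ks$. By the Hölder continuity of $\mu$,
$$|A-\bar A|\le\kappa+C_\kappa(w+s)\quad\text{on }E.$$
The complement of $E$ contributes at most
$$2\kappa\Lambda\int_{\mathbb R^N}e^{-|y|}\,dy+\Lambda\int_{|y|^2>1/(4\kappa)}e^{-|y|}\,dy\le C\kappa$$
to the normalized integral defining $\omega$. Hence
$$\omega(s)\le C\kappa+C_\kappa\,[S(s/\kappa)-S(\kappa s)+s].$$

Choose $\kappa=\theta^j\le1/4$ with $C\kappa\le\delta/2$, and then $k_0$ with $\theta^{k_0}\le\kappa s_\Omega$. Take $s=\theta^ks_0$ and sum the bracket over $k\ge k_0$. By telescoping, the sum is at most $2j(V+K)+2$. Every $k\ge k_0$ with $\omega(\theta^ks_0)>\delta$ contributes at least $\delta/(2C_\kappa)$. This bounds the number of such $k$. ∎

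This proof uses only the upper bound $vg\le K$, so the absorption may be arbitrarily large.

### 3.2 A bound for the dual equation

**Lemma 5.** *Let $0<\ell\le1$, and let $A$ be any smooth function on $[0,\ell]\times\overline\Omega$ with values in $[\lambda,\Lambda]$. Suppose that $\chi$ is a classical solution of*
$$\chi_t+A\Delta\chi=-F,\qquad\partial_\nu\chi=0,\qquad\chi(\ell)=0.$$
*Then for $0<\eta<1$,*
$$\|\chi(0)\|_\infty\le\eta\ell\,\|F\|_\infty+C\eta^{-N/4}\ell^{1/2-N/4}\|F\|_{L^2((0,\ell)\times\Omega)}.$$

*Proof.* Take $0\le w_0\in C_c^\infty(\Omega)$ of mass one, and solve
$$w_t=\Delta(Aw),\qquad\partial_\nu(Aw)=0,\qquad w(0)=w_0.$$
Then $w\ge0$, $\int w(t)=1$, and $\int\chi(0)w_0=\iint Fw$.

The Neumann resolvent $J=(1-\ell\Delta)^{-1}$ is symmetric and preserves positivity and mass. The function $z=Jw$ satisfies
$$\ell z_t=J(Aw)-Aw\le\Lambda z-\lambda w=\lambda\ell\Delta z+(\Lambda-\lambda)z.$$
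By comparison and (T1), $z(t)\le e^\Lambda P_{\lambda t}z(0)\le Ct^{-N/2}$. By the symmetry of $J$,
$$\frac\ell2\frac d{dt}\int wz+\int Aw^2=\int Awz\le Ct^{-N/2}.$$
Integrating over $[\eta\ell,\ell]$ gives
$$\int_{\eta\ell}^\ell\!\int w^2\le C\ell(\eta\ell)^{-N/2}.$$

Split $\iint Fw$ at $t=\eta\ell$. Use $\int w=1$ on the first part and Cauchy–Schwarz on the second. Taking the supremum over $w_0$ proves the claim. ∎

### 3.3 Passing from one scale to the next

For $0<s\le1$ define the weight
$$\rho_s(y)=\rho_s^{x_0}(y)=\int_0^\infty e^{-\xi}\,G_{s(1+\xi)}(x_0,y)\,d\xi.$$
It is smooth, has mass one, and satisfies $\partial_\nu\rho_s=0$. Write $\zeta=|y-x_0|/\sqrt s$. We need three properties of $\rho_s$.

First, there are $b_1,b_2>0$ such that
$$C^{-1}s^{-N/2}e^{-b_2\zeta}\le\rho_s\le Cs^{-N/2}e^{-b_1\zeta}.\tag{8}$$
Both bounds follow from (T1). For the lower one, restrict the integral to $\xi\in[\zeta,\zeta+1]$. For the upper one, use $\xi/2+\zeta^2/(C(1+\xi))\ge b_1\zeta-1/2$.

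Second, integration by parts in $\xi$ gives $s\Delta\rho_s=\rho_s-G_s(x_0,\cdot)$. Since $0\le G_s(x_0,\cdot)\le C\rho_s$ by (T1) and (8),
$$\Delta\rho_s\le\rho_s/s,\qquad|\Delta\rho_s|\le C\rho_s/s.\tag{9}$$

Third, there are $\theta_0\in(0,1/2]$ and $C_1$ such that for all $\theta\le\theta_0$,
$$P_t\rho_{\theta s}\le C_1\rho_s\quad(\lambda s/2\le t\le\Lambda s),\qquad\rho_{\theta s}\le C_\theta e^{-\zeta}\rho_s.\tag{10}$$
Here $C_1$ does not depend on $\theta$. Indeed, (T1) and the inequality $\zeta^2/B\ge b_2\zeta-b_2^2B/4$ give
$$P_t\rho_{\theta s}\le Cs^{-N/2}\int_0^\infty e^{-\xi}\,e^{-\zeta^2/(C(1+\theta\xi))}\,d\xi\le Cs^{-N/2}e^{-b_2\zeta}\int_0^\infty e^{-\xi+C\theta\xi}\,d\xi.$$
The last integral is at most $2$ for small $\theta$, and (8) gives the first bound in (10). The second follows from (8) once $b_1/\sqrt\theta\ge b_2+1$.

The function $\tilde u=e^{-Kt}u$ satisfies $\tilde u_t\le\Delta(A\tilde u)$ and $\partial_\nu(A\tilde u)=0$. Also $u\le\tilde u\le e^Ku$ on $[-s_0,0]$. Define
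$$m(s)=\int_\Omega\rho_s\,\tilde u(-s).$$

**Lemma 6.** *Let $C_0=C_1+1$. For each $\theta\le\theta_0$ there are $C_\theta\ge1$ and $\delta_\theta>0$ such that, for all $s\le s_0$,*
$$m(\theta s)\le C_\theta\,m(s),\qquad\text{and}\qquad m(\theta s)\le C_0\,m(s)\ \text{ if }\ \omega(s)\le\delta_\theta.$$

*Proof.* On $[-s,-\theta s]$ solve the backward problem
$$\varphi_t+A\Delta\varphi=0,\qquad\partial_\nu\varphi=0,\qquad\varphi(-\theta s)=\rho_{\theta s}.$$
Then $\varphi\ge0$ and $\frac d{dt}\int\tilde u\varphi\le0$. Therefore
$$m(\theta s)\le\int\tilde u(-s)\,\varphi(-s).\tag{11}$$
By (9), the function $\exp\big(\Lambda(-\theta s-t)/(\theta s)\big)\rho_{\theta s}$ is a supersolution of the backward problem. With (10) we obtain
$$0\le\varphi\le e^{\Lambda/\theta}\rho_{\theta s}\le C_\theta e^{-\zeta}\rho_s.\tag{12}$$
This proves the first assertion. It also provides $R_\theta$ such that $\varphi(-s)\le\rho_s$ wherever $\zeta\ge R_\theta$.

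Let $\bar A$ attain the minimum in $\omega(s)$, and put $\bar\varphi(t)=P_{\bar A(-\theta s-t)}\rho_{\theta s}$. This solves the backward problem with the constant coefficient $\bar A$, so it also satisfies (12). By (10), $\bar\varphi(-s)\le C_1\rho_s$. By (9), (12) and (8),
$$|\Delta\bar\varphi|\le\frac C{\theta s}\bar\varphi\le C_\theta s^{-1-N/2}e^{-\zeta}.$$

The difference $\chi=\varphi-\bar\varphi$ vanishes at $t=-\theta s$ and solves $\chi_t+A\Delta\chi=-F$, where $F=(A-\bar A)\Delta\bar\varphi$. We have
$$\|F\|_\infty\le C_\theta s^{-1-N/2},\qquad\|F\|_2^2\le C_\theta s^{-1-N/2}\omega(s).$$
Lemma 5, with $\ell=(1-\theta)s\in[s/2,s]$, gives
$$\|\chi(-s)\|_\infty\le C_\theta s^{-N/2}\big(\eta+\eta^{-N/4}\omega(s)^{1/2}\big).$$

Where $\zeta\le R_\theta$, we have $\rho_s\ge C^{-1}e^{-b_2R_\theta}s^{-N/2}$. Choose first $\eta$ and then $\delta_\theta$ small, depending on $\theta$. If $\omega(s)\le\delta_\theta$, then $|\chi(-s)|\le\rho_s$ on this set. Thus $\varphi(-s)\le C_0\rho_s$ on all of $\Omega$, and (11) gives the second assertion. ∎

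### 3.4 The pointwise estimate

We state the result in the original time variable.

**Proposition 7.** *Let $M\ge1$ and suppose that $u\le M$ on $[t_0-s_0,t_0]\times\Omega$. For every $\varepsilon>0$,*
$$u(t_0,x_0)\le C+C_\varepsilon M^\varepsilon\int_\Omega\rho^{x_0}_{s_0}(y)\,u(t_0-s_0,y)\,dy.$$
*The constants do not depend on $M,s_0,t_0,x_0$.*

*Proof.* Translate time again so that $t_0=0$. Let $\theta\le\theta_0$ and $s_k=\theta^ks_0$. Lemmas 4 and 6 give
$$m(s_k)\le C_\theta^{\,n(\theta,\delta_\theta)}\,C_0^k\,m(s_0)\qquad(k\ge0).\tag{13}$$

To pass from averages to a point value, let $A_0=A(0,x_0)$ and
$$I(\xi)=\int G_{A_0\xi}(x_0,y)\,\tilde u(-\xi,y)\,dy.$$
Then $I(0+)=u(0,x_0)$. By (T1) and (8), $I(s_k)\le Cm(s_k)$. Moreover,
$$I'(\xi)\ge\int\big(A_0-A(-\xi,y)\big)\,\tilde u(-\xi,y)\,\Delta_yG_{A_0\xi}(x_0,y)\,dy.$$
Use (T1) and (7) with $\gamma=\gamma_1$. For $\xi\le s_0/2$, the right-hand side is at most $CM^{1+q_1}\xi^{-1}(\xi/s_0)^{\gamma_1/2}$ in absolute value. Integration over $(0,s_k)$ yields
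$$u(0,x_0)\le Cm(s_k)+CM^{1+q_1}\theta^{k\gamma_1/2}\qquad(k\ge1).\tag{14}$$

Choose $\theta\le\theta_0$ so small that
$$\frac{2(1+q_1)\log C_0}{\gamma_1\log(1/\theta)}\le\varepsilon.$$
This is possible because $C_0$ is independent of $\theta$. Let $k\ge1$ be the least integer with $M^{1+q_1}\theta^{k\gamma_1/2}\le1$. Then
$$k\le1+\frac{2(1+q_1)\log M}{\gamma_1\log(1/\theta)},\qquad\text{so}\qquad C_0^k\le C_0M^\varepsilon.$$
Inserting (13) into (14) completes the proof. ∎

**Proof of (5).** Let $0<\varepsilon<1$ and $\sigma=N/(2(1-\varepsilon))$. Put
$$Y=\sup_{0<t\le T}\min\{t,1\}^\sigma\,(1+\|u(t)\|_\infty),$$
which is finite because $T<T^*$. Apply Proposition 7 with $s_0=\frac12\min\{t_0,1\}$ and $M=Ys_0^{-\sigma}$. By (8),
$$\|u(t_0)\|_\infty\le C+C_\varepsilon LY^\varepsilon s_0^{-\sigma\varepsilon-N/2}.$$
Since $\sigma\varepsilon+N/2=\sigma$, we get $Y\le C+C_\varepsilon LY^\varepsilon$. Hence $Y\le C_\varepsilon(1+L)^{1/(1-\varepsilon)}$. This is (5), after renaming $\varepsilon$. ∎

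## 4. The estimate with self-diffusion

Now assume the second alternative in (H3).

**Lemma 8.** *There are $\eta\in(0,1)$ and $M_0$ with the following property. Let $M\ge M_0(1+L)$, $\tau=1/\Sigma'(M)$ and $2\tau<t_0\le T$. If $u\le M$ on $[t_0-2\tau,t_0]\times\Omega$, then $u(t_0)\le(1-\eta/2)M$.*

*Proof.* We have $\tau\le CM^{-\alpha}$. By taking $M_0$ large we may assume $M\ge2$ and $2\tau\le1$. Fix $\gamma\in(0,\gamma_1]$ with $q_1\gamma\le\alpha/4$.

*Step 1: a function space.* Let $[\cdot]_\gamma$ denote the spatial Hölder seminorm. Let $X$ be the Banach algebra of continuous functions on $(0,1]\times\overline\Omega$ with finite norm
$$\|h\|_X=\sup_{0<t\le1}\big(\|h(t)\|_\infty+t^{\gamma/2}[h(t)]_\gamma\big).$$
By (T1), $\|P_th_0\|_X\le C_2\|h_0\|_\infty$ for some $C_2\ge1$.

We claim that the operator
$$\mathcal TF(t)=\int_0^t\Delta P_\xi F(t-\xi)\,d\xi$$
is bounded on $X$. Using (T1), $\int\partial_\xi G_\xi\,dy=0$ and $\Delta P_\xi=P_{\xi/2}\Delta P_{\xi/2}$, we obtain for $\psi\in C^\gamma(\overline\Omega)$
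$$\|\Delta P_\xi\psi\|_\infty+\xi^{1/2}\|\nabla\Delta P_\xi\psi\|_\infty\le C\xi^{\gamma/2-1}[\psi]_\gamma.$$
Therefore
$$\|\mathcal TF(t)\|_\infty\le C\|F\|_X\int_0^t\xi^{\gamma/2-1}(t-\xi)^{-\gamma/2}\,d\xi\le C\|F\|_X.$$
For $\ell=|x-x'|$ we also have
$$|\mathcal TF(t,x)-\mathcal TF(t,x')|\le C\|F\|_X\int_0^t\xi^{\gamma/2-1}\min\{1,\ell\xi^{-1/2}\}\,(t-\xi)^{-\gamma/2}\,d\xi.$$
This integral is at most $C\ell^\gamma t^{-\gamma/2}$. On $(0,t/2)$, bound the last factor by $Ct^{-\gamma/2}$. On $(t/2,t)$, bound the minimum by $\ell^\gamma\xi^{-\gamma/2}$. Continuity of $\mathcal TF$ follows by dominated convergence after the substitution $\xi=t\xi'$. The claim is proved.

*Step 2: rescaling.* For $0\le t\le1$ put
$$w(t)=\frac{u(t_0-\tau+\tau t)}M-1\in[-1,0],\qquad B(t)=\tau\mu\big(v(t_0-\tau+\tau t)\big).$$
Then $w_t\le\Delta\Theta(w)+K\tau$ and $\partial_\nu\Theta(w)=0$, where
$$\Theta(h)=h+R(h)+B(1+h),\qquad R(h)=\frac{\Sigma(M(1+h))-\Sigma(M)}{M\Sigma'(M)}-h.$$

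We have $R(0)=R'(0)=0$. By (H3), $|R''|\le C$ on $[-\frac12,\frac12]$, uniformly in $M$. Hence $\|R'(h)\|_X\le C\|h\|_X$ whenever $\|h\|_X\le\frac12$. Integrating along segments in this ball gives
$$\|R(h)-R(\tilde h)\|_X\le C(\|h\|_X+\|\tilde h\|_X)\,\|h-\tilde h\|_X.$$

By (7) with $s=2\tau$,
$$\|B\|_X\le CM^{q_1\gamma}\tau^{1-\gamma/2}\le CM^{-\alpha/4}.$$
Thus, given $\eta$, we can choose $M_0$ so that $\|B\|_X+K\tau\le\eta^2$.

*Step 3: a barrier.* Let $h_0=\max\{w(0),-\eta\}$, so that $\|h_0\|_\infty\le\eta$. Consider
$$\mathcal F(h)=P_th_0+K\tau t+\mathcal T[R(h)+B(1+h)]$$
on the ball $\|h\|_X\le2C_2\eta$, where $2C_2\eta\le\frac12$. By Steps 1 and 2, there is $C_3$, independent of $\eta$ and $M$, such that $\|\mathcal F(h)-P_th_0\|_X\le C_3\eta^2$ and $\mathcal F$ has Lipschitz constant at most $C_3\eta$.

Fix $\eta$ so that also $C_3\eta\le\frac14$. Then $\mathcal F$ has a fixed point $h$ in the ball. Since $h_0\le-\eta+u(t_0-\tau)/M$, (T1) gives
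$$h(1)\le-\eta+CL/M+\eta/4\le-\eta/2,\tag{15}$$
provided $M_0$ is large.

*Step 4: comparison.* By Fubini's theorem and the symmetry of $P_t$, the function $h$ solves $h_t=\Delta\Theta(h)+K\tau$, $h(0)=h_0$, against all $C^{1,2}$ test functions satisfying the Neumann condition.

Put $z=w-h$. Then $\Theta(w)-\Theta(h)=Hz$, where $H$ is bounded and $H\ge\tau\lambda>0$. Since $w(0)\le h_0$, every nonnegative test function $\varphi$ satisfies
$$\int z(1)\varphi(1)\le\int_0^1\!\!\int z\,(\varphi_t+H\Delta\varphi).$$

Choose smooth $H_j\to H$ in $L^2$, with the same upper and lower bounds as $H$. Given $0\le\psi\in C_c^\infty(\Omega)$, solve
$$\partial_t\varphi_j+H_j\Delta\varphi_j=0,\qquad\partial_\nu\varphi_j=0,\qquad\varphi_j(1)=\psi.$$
Then $\varphi_j\ge0$. Multiplication by $\Delta\varphi_j$ gives $\iint H_j|\Delta\varphi_j|^2\le\frac12\|\nabla\psi\|_2^2$. Consequently
$$\int z(1)\psi\le\iint z\,(H-H_j)\Delta\varphi_j\longrightarrow0.$$
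So $w(1)\le h(1)$, and (15) proves the lemma. ∎

**Proof of (6).** Let $Y(t)=C_*(1+L+t^{-1/\alpha})$ with $C_*\ge M_0$. For small $t$ we have $\|u(t)\|_\infty<Y(t)$. Suppose that equality first occurs at some $t_0\le T$, and put $M=Y(t_0)/(1-\eta/4)$. Then
$$\tau\le CM^{-\alpha}\le CC_*^{-\alpha}t_0.$$
If $C_*$ is large, it follows that $2\tau<t_0$ and
$$Y(t_0-2\tau)\le(1-2\tau/t_0)^{-1/\alpha}\,Y(t_0)\le M.$$
Thus $u\le M$ on $[t_0-2\tau,t_0]$. Lemma 8 gives $\|u(t_0)\|_\infty\le(1-\eta/2)M<Y(t_0)$, a contradiction. ∎

## 5. Proofs of Theorem 2 and Corollary 3

**Proof of Theorem 2.** It remains to show that $T^*=\infty$. Suppose that $T^*<\infty$. Since $\|u(t)\|_1\le e^{Kt}\|u_{in}\|_1$, estimate (5) or (6) shows that $u$ is bounded on $[0,T^*)$. Hence $f(u,v)$ and $g(u,v)$ are bounded. In the positive case, $v\ge e^{-Ct}\min v_{in}$. In either case, therefore, $\mu'(v)$ is bounded.

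The following bounds hold uniformly near $T^*$. By (T2), $v$ is Hölder continuous. The function $\Psi=\int_0^vD$ satisfies
$$\Psi_t=D(v)\Delta\Psi+D(v)vg.$$
By (T4), $\nabla v$ is bounded and $v_t$ belongs to every $L^\ell$, $\ell<\infty$.

With $A=\mu(v)+\Sigma'(u)$, the first equation reads
$$u_t=\nabla\cdot(A\nabla u+u\mu'(v)\nabla v)+uf.\tag{16}$$
By (T2), $u$ is Hölder continuous, so $A$ is uniformly continuous. The function $z=\mu(v)u+\Sigma(u)$ satisfies
$$z_t=A\Delta z+Auf+\mu'(v)uv_t,\qquad\partial_\nu z=0.\tag{17}$$
By (T4), $\nabla z$ is bounded. Hence so is $\nabla u=(\nabla z-u\mu'(v)\nabla v)/A$.

In the positive case we must also bound $u$ from below. Test (16) with $u^{-N-2}$ and use Young's inequality to get
$$\frac d{dt}\int u^{-N-1}\le C\int u^{-N-1}.$$
Since $u$ is bounded and uniformly Lipschitz in $x$, we also have $\int u(t)^{-N-1}\ge C^{-1}/\min u(t)$. So $u$ stays away from zero.

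These bounds contradict (T5). ∎

**Proof of Corollary 3.** System (2) satisfies (H1)–(H3). The function $v$ is bounded by the solution of the ordinary differential equation $y'=r_vy-r_cy^{1+c}$ with $y(0)=\|v_{in}\|_\infty$. By Jensen's inequality,
$$\frac d{dt}\int u\le r_u\int u-r_a|\Omega|^{-a}\Big(\int u\Big)^{1+a}.$$
Thus, with constants independent of the data,
$$\|v(t)\|_\infty\le C(1+t^{-1/c}),\qquad\|u(t)\|_1\le C(1+t^{-1/a}).$$
Applying (5) or (6) to the solution restarted at time $\tau/2$ gives (3). Boundedness near $t=0$ follows from continuity. ∎

## 6. Proof of Theorem 1

**Approximation.** Let $\mu=d_u+\phi$. Choose smooth $\mu_j\ge d_u/2$ converging to $\mu$ in $C^1_{loc}([0,\infty))$. Choose smooth positive data that converge to $(u_{in},v_{in})$ in $L^1$ and are bounded in $L^p\times L^\infty$. Theorem 2 gives global solutions $(u_j,v_j)$.

The norms $\|v_j(t)\|_\infty$ and $\|u_j(t)\|_1$ are bounded uniformly in $j$ and $t$. The constants of Section 3 are uniform in $j$. The proof of Corollary 3 gives (3), also uniformly in $j$.

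Apply (T4) first to $v_j$ and then to (17), in which now $A=\mu_j(v_j)$. This bounds $v_j$ and $z_j=\mu_j(v_j)u_j$ in $W^{2,1}_r((\tau,T)\times\Omega)$ for all $0<\tau<T$ and $r<\infty$. Along a subsequence, $u_j$, $v_j$ and their spatial gradients therefore converge locally uniformly on $(0,\infty)\times\overline\Omega$. The limit satisfies (3).

**The initial layer.** We claim that there is $\kappa>0$ such that, uniformly in $j$ and $0<s\le\frac12$,
$$\int_s^{2s}\!\!\int_\Omega\Big(u_j^{\max(1+a,d)}+|\nabla u_j|+(1+u_j)|\nabla v_j|\Big)\le Cs^\kappa.\tag{18}$$
Given (18), summation over dyadic intervals shows that the contribution of $(0,\tau)$ to the space-time integrals in the weak formulation tends to zero with $\tau$, uniformly in $j$. The limit then has the required integrability and is a weak solution with the prescribed data.

To prove (18) we may assume $p<\infty$, replacing $p=\infty$ by a finite $p>\max\{1,d\}$. We drop the index $j$. Below, $\varepsilon>0$ is arbitrarily small, and constants may depend on $\varepsilon$ and on the bounds for the data.

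Put $E_sF(x)=\int\rho_s^xF$. This operator has a symmetric positive kernel of mass one. By (8) and interpolation,
$$\|E_s\|_{L^p\to L^r}\le Cs^{-\frac N2(\frac1p-\frac1r)}\qquad(r\ge p).$$
By (9), $\partial_tE_{s/2}u\le(2\Lambda/s+r_u)E_{s/2}u$. Hence
$$E_{s/2}u(t)\le CE_{s/2}u_{in}\qquad(0\le t\le2s).\tag{19}$$
By (5), $u\le Cs^{-N}$ on $[s/2,2s]$. Proposition 7 with $s_0=s/2$, together with (19), now gives
$$u(t)\le Cs^{-\varepsilon}E_{s/2}(1+u_{in})\qquad(s\le t\le2s).\tag{20}$$
In particular, for $r\ge p$,
$$\int_s^{2s}\!\!\int u^r\le Cs^{1-\frac N2(\frac rp-1)-\varepsilon}.\tag{21}$$
The exponent is positive if $r<p+2p/N$ and $\varepsilon$ is small.

Next let $1<\ell\le p$ and $W=E_{s/2}[(1+u_{in})^\ell]$. Then
$$W\ge1,\qquad\int W\le C,\qquad\Delta W\le2W/s,\qquad\partial_\nu W=0.$$
Testing the inequality $(v^2)_t+2d_v|\nabla v|^2\le d_v\Delta(v^2)+C$ with $W$ gives
$$\int_s^{2s}\!\!\int W|\nabla v|^2\le C.$$
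By (20) and Jensen's inequality, $u^\ell\le Cs^{-\varepsilon}W$ on $[s,2s]$. Testing (16) with $u^{\ell-1}$ gives
$$\frac1\ell\frac d{dt}\int u^\ell+\frac{(\ell-1)\lambda}2\int u^{\ell-2}|\nabla u|^2+r_a\int u^{\ell+a}\le C\int u^\ell(1+|\nabla v|^2).$$
Combining these three facts, we obtain
$$\int_s^{2s}\!\!\int\Big(u^{\ell+a}+u^{\ell-2}|\nabla u|^2+(1+u^\ell)|\nabla v|^2\Big)\le Cs^{-\varepsilon}.\tag{22}$$

Take $\ell=p$. Hölder's inequality gives
$$\int_s^{2s}\!\!\int u^r\le Cs^{1-r/(p+a)-\varepsilon}\qquad(0<r<p+a).$$
Since $\max(1+a,d)<p+\max\{a,2p/N\}$, this estimate or (21) controls the first term in (18).

Now take $\ell=\min\{p,2\}$. The mass bound gives $\int_s^{2s}\!\int u^{2-\ell}\le Cs$. By Cauchy–Schwarz and (22), the gradient terms in (18) are at most $Cs^{1/2-\varepsilon}$. This proves (18).

**Bounded data.** Let $p=\infty$ and $M_j=1+\sup_{[0,1]\times\Omega}u_j$. Proposition 7 with $\varepsilon=\frac12$, together with (19), gives
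$$M_j\le C+CM_j^{1/2}\|u_j(0)\|_\infty.$$
So $M_j$ is bounded. Together with (3), this proves assertion 1.

**Regularity.** For positive times, the limits $v$ and $z=\mu(v)u$ lie locally in every $W^{2,1}_r$, $r<\infty$. They solve the second equation of (1) and equation (17). In particular, $u$, $v$ and the reaction terms are Hölder continuous. Schauder theory then shows that $v_t$ and $\nabla^2v$ are Hölder continuous.

If $\phi\in C^{2+\beta}_{loc}$, the coefficient and the source term in (17) are Hölder continuous. Hence $z$ has Hölder continuous first time derivative and second space derivatives, and so does $u=z/\mu(v)$. This proves assertion 2.

For assertion 3, use the approximate data $(u_{in}+1/j,\,v_{in}+1/j)$ and take $\mu_j\to\mu$ in $C^2_{loc}$. The solutions are uniformly bounded, and the initial values of $v_j$ and $z_j$ are bounded in $C^2$ and satisfy the Neumann condition. The preceding argument therefore applies up to $t=0$.

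Uniqueness for $b,d\ge1$ follows from the $L^2$ stability estimate for classical solutions in the fourth step of the proof of [DT, Theorem 1]. That computation uses bounds on the two solutions and their gradients, and no relation between $a$ and $d$. ∎
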